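\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\s}{\mathfrak s}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Las}{\mathcal S_0^2}
\newcommand{\Om}{\widetilde\Omega^{spin}_4}

\title{Exotic orientable $4$-manifolds from Gluck twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Gluck twist can change the smooth structure of a closed orientable $4$-manifold while preserving its homeomorphism type. One manifold can have arbitrarily many exotic Gluck twists, and there are spin examples in which the sphere is null-homologous. We also give simply connected examples with connected boundary, using Khovanov homology in place of gauge theory. In the proofs, as in work of Ren--Sullivan--Wedrich--Willis--Zhang, a Gluck twist is a change of spin structure that the smooth invariant does not see.
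\end{abstract}

\maketitle

\section{Introduction}
In \cite{Glu}, Gluck studied the following operation on a $4$-manifold $X$. Remove a neighborhood $D^2\times S^2$ of an embedded sphere $S$, and glue it back by the map that rotates $S^2$ once as one goes around $\partial D^2$. The result $X_S$ is the \emph{Gluck twist} of $X$ along $S$. We call the twist \emph{exotic} if $X_S$ is homeomorphic but not diffeomorphic to $X$.

Akbulut \cite{Akb} found an exotic Gluck twist on a nonorientable manifold. To our knowledge, it has remained open whether a compact orientable $4$-manifold can have one; the absence of examples is noted in passing in \cite[Section~1]{RSWWZ}. The difficulty is that the twist preserves the available invariants. It is undone by a single blow-up, an operation that loses no Seiberg--Witten information. Moreover, Ren--Sullivan--Wedrich--Willis--Zhang \cite{RSWWZ} proved that it induces isomorphisms on rational Khovanov skein lasagna modules. We show that exotic Gluck twists nevertheless exist.

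\begin{Thm}[Theorem~\ref{thm:many}]\label{thm:A}
For every $k\ge1$ there are closed oriented smooth $4$-manifolds $X_0,\dots,X_k$, any two of which are homeomorphic, are not diffeomorphic, and differ by a single Gluck twist. For $k=1$ they have fundamental group $\Z/6*\Z/6$ and $b_2=22$.
\end{Thm}

The spheres in Theorem~\ref{thm:A} represent nonzero torsion classes. This can be avoided, at the cost of a larger fundamental group.

\begin{Thm}[Theorem~\ref{thm:null}]\label{thm:B}
There is a closed spin $4$-manifold with an exotic Gluck twist along a null-homologous sphere.
\end{Thm}

If boundary is allowed, the fundamental group can be trivial, and no gauge theory is needed.

\begin{Thm}[Theorem~\ref{thm:sc}]\label{thm:C}
There is a compact simply connected spin $4$-manifold $X$, with connected boundary and $b_2=4$, that has an exotic Gluck twist $X_S$. The rational Khovanov skein lasagna modules of $X$ and $X_S$ are nonzero and isomorphic as graded vector spaces.
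\end{Thm}

The closed examples have nonzero Seiberg--Witten invariants, so the blow-up identity (G2) below gives the following.

\begin{Cor}
There is an exotic pair $X,X'$ of closed oriented $4$-manifolds with nonzero Seiberg--Witten invariants such that $X\#\CPb\cong X'\#\CPb$ and $X\#\CP\cong X'\#\CP$.\qed
\end{Cor}

Our method has a parallel in \cite[Section~7]{RSWWZ}. There, Gluck twists play two roles: they realize changes of spin structure, and they carry lasagna modules along isomorphically. The authors combine these facts to remove the choice of spin structure from their construction. We combine analogous facts in the opposite way, keeping the spin data as a label. Our manifolds consist of parts that look alike topologically, one of which is singled out by a smooth invariant. A Gluck twist permutes the labels on the parts and leaves the smooth invariant where it was. A homeomorphism can undo the permutation, but a diffeomorphism cannot.

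Section~\ref{sec:prelim} states the results that we quote. Section~\ref{sec:outline} describes the construction and the plan of the remaining sections.

\subsection*{Context}
For orientable manifolds, Akbulut--Yasui \cite{AY} gave conditions under which a Gluck twist does nothing, and Kasprowski--Powell--Ray \cite{KPR} compared twists along concordant or homotopic spheres. It has long been known that a twist can change the homotopy type, and our labels are built from such examples. In particular, those of Section~\ref{sec:bordism} use the spun homology spheres studied by Plotnick \cite{Plo}. The invariance of Seiberg--Witten invariants under torsion classes from a rational homology sphere summand goes back to Kotschick--Morgan--Taubes \cite{KMT}. Attaching a rigid piece to control boundary diffeomorphisms, as in Section~\ref{sec:sc}, is an idea of Akbulut--Ruberman \cite{AR}.

Our homeomorphisms $X\to X_S$ do not respect the natural identification of the fundamental groups, or of the boundaries, and the method depends on this. It says nothing about Gluck twists of $S^4$, or of any closed simply connected manifold.

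\section{Preliminaries}\label{sec:prelim}
Manifolds are smooth, compact and oriented. We write $\cong$ for diffeomorphism and $\approx$ for homeomorphism. Homology has integer coefficients unless stated otherwise.

\subsection{Gluck twists and surgery on loops}
The Gluck twist uses the map $\tau(\theta,x)=(\theta,\mathrm{rot}_\theta x)$ of $S^1\times S^2$. Exactly one of the two spin structures on $S^1\times S^2$ extends over $D^2\times S^2$, and $\tau$ exchanges the two. A Gluck twist preserves the fundamental group, and twisting twice along the same sphere returns the original manifold. We also use the following standard facts.
\begin{enumerate}[(G1)]
\item Twisting along finitely many disjoint spheres in a connected manifold gives the same result as twisting along their connected sum \cite[Section~7.1]{RSWWZ}.
\item $X_S\#\CPb\cong X\#\CPb$ and $X_S\#\CP\cong X\#\CP$; see \cite{GS,AY}.
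\item A loop $\gamma\subset M$ has two framings. The two surgeries $M_\gamma=(M\setminus\nu\gamma)\cup(D^2\times S^2)$ differ by the Gluck twist along the belt sphere $0\times S^2$. A spin structure on $M\setminus\nu\gamma$ extends over exactly one of them.
\end{enumerate}

The next lemma is the shift of spin structures used in \cite[Section~7.3]{RSWWZ}.

\begin{Lem}\label{lem:spin}
Let $V$ be simply connected and spin, and let $S\subset int(V)$ be a sphere orthogonal to all of $H_2(V)$, with exterior $V^\circ$. Then $V_S$ is simply connected and spin, and the inclusions of $V^\circ$ identify $H_2(V)$ and $H_2(V_S)$ isometrically. The spin structures induced on $\partial V$ by $V$ and $V_S$ differ by a class in $H^1(\partial V;\Z/2)$ that is nonzero on any curve bounding a disk in $V$ which meets $S$ transversely in one point.
\end{Lem}
\begin{proof}
The map $H_2(V)\to H_2(V,V^\circ)=\Z$ is zero, so $H_1(V^\circ)=\Z$, generated by the meridian of $S$. Since also $H_3(V,V^\circ)=0=H_3(V_S,V^\circ)$, the exact sequences of the two pairs give the claim about $H_2$. The manifold $V^\circ$ has two spin structures, and they differ on the meridian. Hence one extends over $V$ and the other over $V_S$. A curve as in the statement is homologous in $V^\circ$ to a meridian.
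\end{proof}

\subsection{Seiberg--Witten invariants}
Let $X$ be closed with $b_1=0$ and $b^+\ge2$. We write $\SW_X(\s)\in\Z/2$ for the Seiberg--Witten invariant of a spin$^c$ structure $\s$ modulo $2$, and set it to zero unless the expected dimension is zero.
\begin{enumerate}[(S1)]
\item If $X$ is symplectic with canonical spin$^c$ structure $\s_\omega$, then $\SW_X(\s_\omega)=1$, and $\SW_X(\s_\omega+x)=0$ for every nonzero torsion class $x\in H^2(X)$ \cite{Tau1,Tau2}.
\item If $Q$ is a rational homology $4$-sphere, then $\SW_{X\#Q}(\s\#\mathfrak t)=\SW_X(\s)$ for every spin$^c$ structure $\mathfrak t$ on $Q$ \cite{KMT}.
\item Let $M$ be closed with $b_1=1$ and $b^+\ge2$, and let $\gamma$ be a framed loop generating $H_1(M)/\mathrm{Tors}$. Restriction to the exterior of $\gamma$ gives an isomorphism $H^2(M)\cong H^2(M_\gamma)$ and an equivariant bijection $\s\mapsto\s_\gamma$ of spin$^c$ structures. When the moduli space of $(M,\s)$ is one-dimensional, $\SW_{M_\gamma}(\s_\gamma)$ is the evaluation of the class $\mu([\gamma])$ on it \cite[Section~2]{OS}. In particular, $\SW_{M_\gamma}(\s_\gamma)$ depends on $\gamma$ only through its class in $H_1(M)/\mathrm{Tors}$.
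\end{enumerate}
We identify the torsion of $H^2(X)$ with the group of characters $H_1(X)\to\Q/\Z$ by the Bockstein map, and define
\[
\St(X):=\{x\in H^2(X): 3x=0\text{ and }\SW_X(\s+x)=\SW_X(\s)\text{ for all }\s\}.
\]
Orientation-preserving diffeomorphisms preserve this subgroup.

\subsection{Khovanov skein lasagna modules}\label{sec:las}
This subsection is needed only in Section~\ref{sec:sc}. Let $\Las(X)$ be the rational Khovanov skein lasagna module \cite{MWW}, and let $s(X;\alpha)\in\Z\cup\{-\infty\}$, for $\alpha\in H_2(X)$, be the lasagna $s$-invariant of Ren--Willis \cite{RW}.
\begin{enumerate}[(L1)]
\item If $\alpha$ is represented by a connected surface of genus $g$, then $2g\ge s(X;\alpha)+\alpha^2$. For an orientation-preserving embedding $i\colon X\hookrightarrow X'$ we have $s(X;\alpha)\ge s(X';i_*\alpha)$. The invariant $s$ is additive under connected sums, and $s(\CPb;0)=0$ \cite[Sections~4 and~6]{RW}.
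\item If $X$ is a $2$-handlebody and some $s(X;\alpha)$ is finite, then $\Las(X)\ne0$ \cite[Section~5.1]{RW}. Also $\Las(X\natural X')\cong\Las(X)\otimes\Las(X')$ \cite{MN}.
\item If $[S]$ is orthogonal to all of $H_2(X)$, then $\Las(X)\cong\Las(X_S)$ as graded vector spaces \cite[Theorem~7.1]{RSWWZ}.
\item There are homeomorphic knot traces $W_1,W_2$ with framing $-2$, with generators $\alpha_i\in H_2(W_i)$, such that $s(W_1;\alpha_1)>2$ and $W_2$ is the trace of a slice knot. This is Yasui's pair \cite{Yas} with unknotted companion, $n=-2$ and $m=0$; see \cite[Theorem~1.3]{RW} and its proof.
\end{enumerate}

\section{Outline}\label{sec:outline}
\subsection{Labels}
Let $E$ be the elliptic surface obtained from a $K3$ surface by two logarithmic transforms of multiplicity $3$. It is K\"ahler, with $\pi_1=\Z/3$, Euler characteristic $24$ and signature $-16$ \cite{GS}. Its canonical class is twice the sum of the two multiple fibers, so it is spin. Let $R$ be the result of surgery on a loop in $S^1\times S^3$ that winds three times around $S^1$. This is a spin rational homology sphere with $\pi_1=\Z/3$. Fix a framed loop $a\subset R$ generating $\pi_1(R)$.

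By Hambleton--Kreck \cite[Theorem~C]{HK}, closed oriented $4$-manifolds with finite cyclic fundamental group are classified up to homeomorphism by that group, the intersection form, the $w_2$-type and the Kirby--Siebenmann invariant. Hence there is an orientation-preserving homeomorphism
\begin{equation}\label{eq:h}
h\colon K3\#R\longrightarrow E.
\end{equation}
By Quinn's smoothing theorem for $0$- and $1$-handles \cite{Qui}, \cite[Section~8.1]{FQ}, we may isotope $h$ so that it restricts to a diffeomorphism on a neighborhood of $a$. We denote the framed loop $h(a)\subset E$ by $a$ as well.

\begin{Def}
A \emph{label} is a closed connected $4$-manifold $N$ with a framed loop $s$, such that $b_2(N)=0$ and $H_1(N)=\Z[s]\oplus F$ with $F$ finite of order prime to $3$. For $B\in\{E,R\}$, put
\[
B[N]:=(B\setminus\nu a)\cup_{S^1\times S^2}(N\setminus\nu s),
\]
glued by the identity on $S^1$ and the antipodal map on $S^2$. For labels $N_0,\dots,N_k$, put
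\[
X(N_0,\dots,N_k):=E[N_0]\#R[N_1]\#\cdots\#R[N_k].
\]
\end{Def}

The manifold $B[N]$ is the outgoing end of the cobordism obtained from $(B\sqcup N)\times I$ by attaching $S^1\times B^3\times I$. This amounts to a $1$-handle and a $2$-handle, so $B[N]$ is a surgery on $B\#N$ along a loop representing $sa^{-1}$. Therefore
\[
\pi_1(B[N])=(\langle a\mid a^3\rangle*\pi_1N)/(a=s),\qquad H_1(B[N])=\langle a\rangle\oplus F,\qquad \chi(B[N])=\chi(B).
\]
In particular $R[N]$ is a rational homology sphere. The manifold $X(N_0,\dots,N_k)$ has $b_1=0$, $b_2=22$ and signature $-16$, so all diffeomorphisms between such manifolds preserve orientation. We write $a_i$ for the class of $a$ in the $i$-th summand.

\subsection{Turning insensitivity into an obstruction}
Topologically all the summands play the same role, but smoothly the zeroth one is special, whatever its label.

\begin{Thm}\label{thm:main}
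\begin{enumerate}
\item The homeomorphism type of $X(N_0,\dots,N_k)$ does not depend on the order of the labels.
\item The invariant $\SW$ of $X(N_0,\dots,N_k)$ is not identically zero. Every diffeomorphism $X(N_0,\dots,N_k)\to X(N_0',\dots,N_k')$ takes the subgroup $\langle a_0\rangle\subset H_1$ to $\langle a_0\rangle$.
\end{enumerate}
\end{Thm}

Suppose that the labels differ from each other by Gluck twists away from $s$. By (G1), any permutation of the labels is then realized by a single Gluck twist. To see that this twist is exotic, it remains to read off the label $N_0$ from the manifold together with the subgroup $\langle a_0\rangle$. This is a problem in algebraic topology.

\subsection{Organization of the remaining sections}
Section~\ref{sec:main} proves Theorem~\ref{thm:main}. In Section~\ref{sec:w2} we construct labels that can be read from $w_2$, and in Section~\ref{sec:bordism} labels that can be read from spin bordism. Section~\ref{sec:sc} treats the simply connected case. There the labels are spin structures on the boundary, and the lasagna $s$-invariant replaces $\SW$.

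\section{The distinguished summand}\label{sec:main}
\subsection{The statement}
Theorem~\ref{thm:main} rests on the following computation.

\begin{Prop}\label{prop:St}
For every label $N$, the invariant $\SW_{E[N]}$ is not identically zero and $\St(E[N])=0$.
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:St}]
The homeomorphism \eqref{eq:h} matches the parametrized neighborhoods of $a$, so it induces $K3\#R[N_0]\approx E[N_0]$. Hence
\[
X(N_0,\dots,N_k)\approx K3\#R[N_0]\#\cdots\#R[N_k],
\]
which proves (1).

Put $X=X(N_0,\dots,N_k)$. By (S2), $\SW_X(\s)$ equals $\SW_{E[N_0]}$ of the restriction of $\s$. So $\SW_X\ne0$, and a class $x$ with $3x=0$ lies in $\St(X)$ exactly when its restriction to $E[N_0]$ is zero. As a character, this says that $x(a_0)=0$. The $3$-torsion of $H_1(X)$ is $\bigoplus_i\langle a_i\rangle$. Thus $\langle a_0\rangle$ is the subgroup of the $3$-torsion annihilated by $\St(X)$, which proves (2).
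\end{proof}

\subsection{Comparing two surgeries}
\begin{proof}[Proof of Proposition~\ref{prop:St}]
The manifold $M=E\#N$ has $b_1=1$ and $b^+=3$. Surgery on a loop of class $s-a$ gives $E[N]$. Surgery on $s$ gives $E\#N_s$, where $N_s$ is a rational homology sphere with $H_1(N_s)=F$. Since $a$ is torsion, the two loops represent the same generator of $H_1(M)/\mathrm{Tors}$.

Applying (S3) to both loops gives an isomorphism $H^2(E[N])\cong H^2(E)\oplus H^2(N_s)$ and an equivariant bijection of spin$^c$ structures that preserves $\SW$. The group $H^2(N_s)$ has order prime to $3$, so the $3$-torsion of $H^2(E[N])$ corresponds to the torsion of $H^2(E)$. For any spin$^c$ structure $\mathfrak t$ on $N_s$, (S1) and (S2) show that the invariant is $1$ on $\s_\omega\#\mathfrak t$. They also show that it is $0$ on $(\s_\omega+x)\#\mathfrak t$ for every nonzero torsion class $x\in H^2(E)$.
\end{proof}

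\section{Labels read by \texorpdfstring{$w_2$}{w2}}\label{sec:w2}
\subsection{The statements}
Fix $k\ge1$. Let $P=\#^{k+1}(S^1\times S^3)$, with free generators $s,t_1,\dots,t_k$ of $\pi_1(P)$. Represent $s$ by a framed loop. Choose loops $c_j$ representing $t_j^2s^{-2}$, disjoint from $s$ and from each other.

Each $c_j$ is zero in $H_1(P;\Z/2)$, so all spin structures on $P$ extend over the same one of the two surgeries on $c_j$. Call its framing $0$, and call the other framing $1$. For $u\in\{0,1\}^k$, let $N_u$ be the result of surgery on all the $c_j$ with framings $u_j$. Then $H_1(N_u)=\Z[s]\oplus(\Z/2)^k$ and $\chi(N_u)=0$, so $N_u$ is a label. Let $|u|$ be the number of nonzero entries of $u$.

\begin{Thm}\label{thm:many}
Choose $v_0,\dots,v_k\in\{0,1\}^k$ with $|v_m|=m$. Let $X_m$ be the manifold with labels $N_{v_0},\dots,N_{v_k}$, ordered so that $N_{v_m}$ comes first. Then any two of $X_0,\dots,X_k$ are homeomorphic, are not diffeomorphic, and differ by a single Gluck twist.
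\end{Thm}

Let $X=X(N_{u_0},\dots,N_{u_k})$ for arbitrary vectors $u_i=(u_{ij})_j$. Write $t_{ij}$ and $c_{ij}$ for the copies of $t_j$ and $c_j$ in the $i$-th summand, and put $e_{ij}=t_{ij}-a_i$. Then
\[
H_1(X)=\bigoplus_i(\Z/3)\,a_i\ \oplus\ \bigoplus_{i,j}(\Z/2)\,e_{ij}.
\]

\begin{Prop}\label{prop:w2}
\begin{enumerate}
\item The images in $H_1(X)$ of the subgroups of order $6$ of $\pi_1(X)$ are exactly the subgroups $\langle a_i,e_{ij}\rangle$.
\item There is a unique class $w\in H^2(X)$ with $2w=0$ that reduces to $w_2(X)$. As a character, it satisfies $w(e_{ij})=u_{ij}/2$.
\end{enumerate}
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:many} assuming Proposition~\ref{prop:w2}]
The $X_m$ are homeomorphic by Theorem~\ref{thm:main}(1). Any two of them differ only in the framings of some of the loops $c_{ij}$. By (G3) and (G1), they differ by one Gluck twist.

Consider the images in $H_1(X)$ of the subgroups of order $6$ of $\pi_1(X)$. Count those that contain $a_0$ and on which $w$ is nonzero. By Theorem~\ref{thm:main}(2), this count is a diffeomorphism invariant. By Proposition~\ref{prop:w2}, it equals $|u_0|$, which is $m$ for $X_m$.
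\end{proof}

\subsection{Finite subgroups and the Stiefel--Whitney class}
\begin{proof}[Proof of Proposition~\ref{prop:w2}]
(1) The group $\langle a,t\mid a^3,\ t^2=a^2\rangle$ is cyclic of order $6$, generated by $t$, with $a=t^4$. The $i$-th summand of $X$ has fundamental group
\[
\langle a_i,t_{i1},\dots,t_{ik}\mid a_i^3,\ t_{ij}^2=a_i^2\rangle.
\]
This is the amalgam of the $k$ groups $\langle t_{ij}\rangle\cong\Z/6$ over $\langle a_i\rangle$. In particular $\pi_1(X)=\Z/6*\Z/6$ when $k=1$. Every finite subgroup of an amalgam is conjugate into a factor \cite[Section~I.4.3]{Ser}. So the subgroups of order $6$ are the conjugates of the $\langle t_{ij}\rangle$, whose images are the $\langle a_i,e_{ij}\rangle$.

(2) The group $H^2(X)$ has no element of order $4$, so its $2$-torsion injects into $H^2(X;\Z/2)$. This gives uniqueness.

Let $A$ be the manifold constructed like $X$, but without the surgeries on the $c_{ij}$. It is spin, because the spin structure on each copy of $P$ can be chosen along $s$ to match that of $E$ or $R$ along $a$. Let $A^\circ\subset X$ be the exterior of the $c_{ij}$ in $A$. The group $H^2(X,A^\circ)$ is free on the Thom classes of the belt spheres $S_{ij}$. The spin structure on $A^\circ$ fails to extend over $\nu S_{ij}$ exactly when $u_{ij}=1$. Hence
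\[
w_2(X)=\sum_{i,j}u_{ij}\,PD[S_{ij}]\pmod2.
\]

We have $H_1(A^\circ)=\bigoplus(\Z/3)a_i\oplus\bigoplus\Z e_{ij}$ and $[c_{ij}]=2e_{ij}$. Let $y\in H^1(A^\circ;\Q)$ take the value $1/2$ on $e_{ij}$ and vanish on the other generators. Its coboundary in $H^2(X,A^\circ;\Q)$ is, up to sign, the Thom class of $S_{ij}$. So $y$ modulo $\Z$ extends to a character of $H_1(X)$, whose Bockstein is $\pm PD[S_{ij}]$. This character has order $2$, is nonzero on $e_{ij}$, and vanishes on the other generators. Summing over the pairs with $u_{ij}=1$ gives $w$.
\end{proof}

\section{Labels read by spin bordism}\label{sec:bordism}
\subsection{The statements}
Let $\Sigma$ be an aspherical integral homology $3$-sphere, such as $\Sigma(2,3,7)$. Its fundamental group $\Pi$ is torsion-free, freely indecomposable and not cyclic. Let $T^0$ and $T^1$ be the surgeries on $S^1\times\Sigma$ along $S^1\times\{pt\}$, with the product framing and the other framing respectively. They are integral homology spheres with fundamental group $\Pi$. They differ by the Gluck twist along a sphere $S$ that bounds a punctured copy of $\{\theta_0\}\times\Sigma$.

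Fix $1\ne g\in\Pi$, represented by a loop in a slice $\{\theta\}\times\Sigma$ with $\theta\ne\theta_0$. Form $T^\epsilon\#(S^1\times S^3)\#(S^1\times S^3)$, with new generators $s,t$. Choose disjoint framed loops $s$ and $c$, where $c$ represents $g^{-1}t^5s^{-5}$. We make all these choices away from $\nu S$ and from the punctured slice bounded by $S$, in the same way for both $\epsilon$.

Let $N^\epsilon$ be the result of surgery on $c$. Then $H_1(N^\epsilon)=\Z[s]\oplus\Z/5$ and $\chi(N^\epsilon)=0$, so $N^\epsilon$ is a label. The sphere $S$ still bounds in $N^\epsilon\setminus\nu s$.

\begin{Thm}\label{thm:null}
The manifold $X=X(N^0,N^1)$ is spin. The manifold $X'=X(N^1,N^0)$ is an exotic Gluck twist of $X$ along a null-homologous sphere.
\end{Thm}

For $B\in\{E,R\}$, the fundamental group of $B[N^\epsilon]$ is the amalgam
\[
\Gamma=\Pi*_{g=z}L,\qquad L=\langle a,t\mid a^3\rangle,\qquad z=t^5a^{-5},
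\]
taken over an infinite cyclic group. We write $\Om(K)$ for the quotient of $\Omega_4^{spin}(K)$ by $\Omega_4^{spin}(pt)$.

\begin{Prop}\label{prop:bordism}
\begin{enumerate}
\item The group $\Gamma$ is freely indecomposable.
\item The manifold $B[N^\epsilon]$ has a unique spin structure. Its class in $\Om(K(\Gamma,1))$ is zero for $\epsilon=0$ and nonzero for $\epsilon=1$.
\end{enumerate}
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:null} assuming Proposition~\ref{prop:bordism}]
Both manifolds have a unique spin structure, and they are homeomorphic by Theorem~\ref{thm:main}(1). By (G1), they differ by the Gluck twist along the connected sum of the two copies of $S$, which is null-homologous.

Suppose that $f\colon X\to X'$ is a diffeomorphism. Write both fundamental groups as $\Gamma_0*\Gamma_1$, with $\Gamma_i\cong\Gamma$ coming from the $i$-th summand. The group $\Gamma$ is freely indecomposable and not cyclic. By the Kurosh subgroup theorem, $f_*$ therefore permutes the two factors up to conjugacy. By Theorem~\ref{thm:main}(2), it does not exchange them. So $f_*$ descends to the quotients by the normal closure of $\Gamma_1$, and it matches the reduced spin bordism classes of $X$ and $X'$ over these quotients.

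The second summand maps trivially to the quotient, so these classes are those of $E[N^0]$ and $E[N^1]$. The first is zero and the second is not, a contradiction.
\end{proof}

\subsection{Free indecomposability}
\begin{proof}[Proof of Proposition~\ref{prop:bordism}(1)]
Suppose that $\Gamma=G*G'$. By the Kurosh subgroup theorem we may assume, after conjugating and relabeling, that $\Pi\subset G$. By the same theorem, $L\cap G$ is a free factor of $L$. It contains the element $z=g$, which has infinite order.

Suppose that $L\cap G\ne L$. By Grushko's theorem, $L=\langle y\rangle*\Z/3$, where $L\cap G=\langle y\rangle$ is infinite cyclic. The image of $z$ in $H_1(L)/\mathrm{Tors}$ is five times a generator, so $z=y^{\pm5}$. Hence $L/\langle\!\langle z\rangle\!\rangle\cong\Z/5*\Z/3$ is infinite. But this quotient is $\langle a,t\mid a^3,\ t^5=a^5\rangle$, in which $a=t^{10}$, so it is finite cyclic.

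Therefore $L\subset G$. Since $\Pi$ and $L$ generate $\Gamma$, the group $G'$ is trivial.
\end{proof}

\subsection{The bordism class}
\begin{proof}[Proof of Proposition~\ref{prop:bordism}(2)]
By construction, $B[N^\epsilon]$ is the outgoing end of a cobordism $U$ built on
\[
B\sqcup(S^1\times\Sigma)\sqcup(S^1\times S^3)\sqcup(S^1\times S^3)
\]
from $1$-handles and three $2$-handles. The outgoing end includes isomorphically on fundamental groups, so $\pi_1(U)=\Gamma$. The $2$-handles are attached along $S^1\times\{pt\}$, $c$ and $sa^{-1}$. These loops form a basis for the first homology of the incoming end with $\Z/2$ coefficients. So exactly one spin structure on the incoming end extends over $U$. On the circle factor of $S^1\times\Sigma$, it is the bounding structure if $\epsilon=0$ and the nonbounding one if $\epsilon=1$. In particular $B[N^\epsilon]$ is spin, and its spin structure is unique because $H_1(B[N^\epsilon])=\Z/15$.

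We compute the class of the incoming end in $\Om(K(\Gamma,1))$. Each $S^1\times S^3$ bounds $S^1\times B^4$ over $K(\Gamma,1)$. The component $B$ contributes nothing, since $\Om(K(\Z/3,1))=0$ by the Atiyah--Hirzebruch spectral sequence. What remains is the class of
\[
S^1\times\Sigma\longrightarrow\Sigma\longrightarrow K(\Gamma,1).
\]
For $\epsilon=0$, this bounds $D^2\times\Sigma$.

For $\epsilon=1$, take as a model for $K(\Gamma,1)$ the union of $\Sigma$ and $K(L,1)$, joined by a cylinder from $g$ to $z$. Collapse everything outside a small ball in $\Sigma$ that misses $g$. This gives a map $K(\Gamma,1)\to S^3$ of degree one on $\Sigma$. The preimage in $S^1\times\Sigma$ of a generic point is a circle with the nonbounding spin structure. So our class maps to the generator of $\Om(S^3)\cong\Omega_1^{spin}=\Z/2$.
\end{proof}

\section{Simply connected examples}\label{sec:sc}
\subsection{The statements}
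Let $W_1,W_2$ be as in (L4). Fix a homeomorphism between them that restricts to a diffeomorphism of the boundaries, and use it to identify both boundaries with one $3$-manifold $Y_0$.

By Myers \cite{Mye}, every knot in $Y_0$ is concordant to a knot with hyperbolic exterior. Let $\kappa$ be such a knot concordant to the unknot, and put $K=\kappa\#4_1\#4_1$. Since $4_1\#4_1$ is slice, $K\times\{1\}$ bounds a disk $D\subset Y_0\times[0,1]$. Let $\bar D\subset Y_0\times[1,2]$ be its reflection, and put
\[
C=(Y_0\times[0,1])\cup\nu\bar D\ \subset\ Y_0\times[0,2].
\]
Then $C$ is the trace of an integral surgery on $K$; let $Y$ be its outgoing end. The sphere $D\cup\bar D\subset C$ has trivial normal bundle. Let $V_i^0=W_i\cup_{Y_0}C$, and let $V_i^1$ be its Gluck twist along $D\cup\bar D$.

The manifold $V_i^0$ is a simply connected $2$-handlebody. Its second homology is generated by $\alpha_i$ and $[D\cup\bar D]$, with intersection form $\langle-2\rangle\oplus\langle0\rangle$, so it is spin. By Lemma~\ref{lem:spin}, $V_i^1$ is also simply connected and spin, with the same intersection form. All four manifolds have boundary $Y$, and $V_1^\epsilon\approx V_2^\epsilon$.

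\begin{Thm}\label{thm:sc}
The manifold $X'=V_1^1\natural V_2^0$ is an exotic Gluck twist of $X=V_1^0\natural V_2^1$. Moreover $\Las(X')\cong\Las(X)\ne0$.
\end{Thm}

The following two propositions say that the label $\epsilon$ can be read from the boundary, and that the first summand is smoothly special.

\begin{Prop}\label{prop:boundary}
The manifold $Y$ is irreducible. No diffeomorphism of $Y$ takes a spin structure induced by some $V_i^0$ to one induced by some $V_j^1$.
\end{Prop}

\begin{Prop}\label{prop:sphere}
If $r$ lies in the radical of the intersection form of $X$, then $\pm\alpha_1+r$ is not represented by an embedded sphere in $X$.
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:sc} assuming Propositions~\ref{prop:boundary} and~\ref{prop:sphere}]
We have $X\approx V_2^0\natural V_1^1=X'$. By (G1), the two manifolds differ by one Gluck twist.

Suppose that $f\colon X'\to X$ is a diffeomorphism. It preserves orientation, since both forms are negative semidefinite and nonzero. It also preserves the unique spin structures. Both boundaries are $Y\#Y$. Since $Y$ is irreducible, the essential sphere in $Y\#Y$ is unique up to isotopy. So we may assume that $f$ maps the two punctured summands to the two punctured summands. By Proposition~\ref{prop:boundary}, it takes the summand $\partial V_2^0$ of $\partial X'$ to the summand $\partial V_1^0$ of $\partial X$.

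Modulo the radical, the only classes of square $-2$ are $\pm\alpha_1$ and $\pm\alpha_2$. The image of such a class $\alpha$ in the free abelian group $H_2(X,\partial X)$ is divisible by $2$. Let $b(\alpha)\in H_1(\partial X)$ be the boundary of its half, and define $b$ for $X'$ in the same way. The map $b$ commutes with $f_*$ and is unchanged by adding elements of the radical. Moreover $b(\pm\alpha_i)$ is a nonzero element of the $i$-th summand of $H_1(Y\#Y)$. It follows that $f_*\alpha_2=\pm\alpha_1+r$ with $r$ in the radical. But $W_2$ is the trace of a slice knot, so $\alpha_2$ is represented by a sphere in $W_2\subset X'$. This contradicts Proposition~\ref{prop:sphere}.

Finally, by (L2) and (L3), both lasagna modules are isomorphic to $\Las(V_1^0)\otimes\Las(V_2^0)$. The inclusion $C\subset Y_0\times[0,2]$ embeds $V_i^0$ in $W_i$. Since $W_2$ is the $(-2)$-trace of a slice knot, it embeds in the $(-2)$-trace of the unknot, and hence in $\#^2\CPb$. By (L1) and (L4), $s(V_1^0;\alpha_1)$ and $s(V_2^0;0)$ are therefore finite. So both tensor factors are nonzero by (L2).
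\end{proof}

\subsection{Spin structures on the boundary}
\begin{proof}[Proof of Proposition~\ref{prop:boundary}]
The exterior of $K$ is the union of the exteriors of its three summands and the product of a four-holed sphere with $S^1$. The circle fibers of this product are meridians of $K$. The surgery slope meets a fiber once. So $Y$ is the union of three hyperbolic pieces and $\Delta\times S^1$, where $\Delta$ is a pair of pants. Hence $Y$ is irreducible, and this is its JSJ decomposition.

The piece $\Delta\times S^1$ is the only Seifert piece, and its Seifert fibration is unique up to isotopy. Let $\mu$ be a fiber, framed by the nearby fibers. Then every diffeomorphism of $Y$ preserves the isotopy class of the unoriented framed knot $\mu$.

For a spin structure $\s$ on $Y$, put $\s(\mu)=0$ if $\s$ extends over a $2$-handle attached along the framed knot $\mu$, and $\s(\mu)=1$ otherwise. This value is preserved by diffeomorphisms of $Y$. Changing $\s$ by $x\in H^1(Y;\Z/2)$ changes the value by $x(\mu)$.

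In $V_i^0$, the framed knot $\mu$ bounds a framed cocore of the $2$-handle $\nu\bar D$. So the spin structure induced by $V_i^0$ has value $0$. This cocore meets $D\cup\bar D$ once. By Lemma~\ref{lem:spin}, the spin structure induced by $V_j^1$ has value $1$.
\end{proof}

\subsection{The genus bound}
\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
As noted above, $V_1^0$ embeds in $W_1$, and $V_2^0$ embeds in $\#^2\CPb$. So $V_2^1$ embeds in a Gluck twist of $\#^2\CPb$. Blowing up a point outside its image and using (G2), we embed $V_2^1$ in $\#^3\CPb$. This gives an embedding
\[
X\hookrightarrow W_1\#(\#^3\CPb)
\]
that takes $\alpha_1$ to $\alpha_1$. The target is negative definite, so the radical maps to zero.

A sphere representing $\pm\alpha_1+r$ would therefore give a sphere representing $\alpha_1$ in the target. By (L1) and (L4), we would obtain $0\ge s(W_1;\alpha_1)-2>0$, which is impossible.
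\end{proof}

\end{document}
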